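# Small analytic data for the Prandtl equations: global existence with an outer flow, blow-up without one

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ignatova and Vicol asked whether analytic perturbations of size $\varepsilon$ of the error-function boundary layer with constant outer velocity $\kappa$ are global in time. We answer this question. The solution is global whenever $|\kappa|\ge e^{-c/\varepsilon}$, with no monotonicity assumption. For $\kappa=0$, arbitrarily small data blow up, and the optimal lifespan is $\exp(\Theta(1/\varepsilon))$. The exponential scale of the stability threshold in $\kappa$ is also optimal. The blow-up theorem gives counterexamples to two global existence statements in the literature.

## 1. Introduction

We study the Prandtl equations on $x\in\mathbb R$, $y>0$, with constant outer flow $\kappa\in\mathbb R$:
$$
u_t+uu_x+vu_y=u_{yy},\qquad v=-\int_0^y u_x\,dy',\qquad u|_{y=0}=0,\qquad u|_{y=\infty}=\kappa. \tag{P}
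$$
With $\Phi(z)=\operatorname{erf}(z/2)$, the shear flow $\kappa\Phi(y/\sqrt{1+t})$ is a solution. We take
$$u_0=\kappa\Phi(y)+w_0(x,y),\qquad w_0(x,0)=0,$$
where $w_0$ is analytic in $x$ and of size $\varepsilon$.

### 1.1 Previous results

P. Zhang and Z. Zhang [15] obtained a lifespan $T\gtrsim\varepsilon^{-4/3}$ when $\kappa$ is of size $\varepsilon$, and asked about the sharp lifespan. Ignatova and Vicol [8] proved
$$T\ge\exp\big(\varepsilon^{-1}/\log\varepsilon^{-1}\big)$$
for every $\kappa$. They wrote: "Whether solutions arising from sufficiently small initial datum are in fact global in time remains open, and this may depend on whether $\kappa\lesssim\varepsilon$ or $\varepsilon\ll\kappa$."

For data strictly monotone in $y$, with an inflow boundary, global weak solutions are due to Xin and L. Zhang [14], and global classical solutions to Jia, Lei and Yuan [10]. Our data may be non-monotone and may contain reversed flow.

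Blow-up was proved by E and Engquist [6] and by Kukavica, Vicol and Wang [11]. It was described precisely by Collot, Ghoul, Ibrahim and Masmoudi [3]. These results do not apply to data that are small in the norms of [8, 15].

Global existence for small data satisfying $\int_0^\infty u_0\,dy=0$ is asserted by Paicu and P. Zhang [13a] for zero or time-decaying outer flow, and by Wang, Wang and Zhang [13b] in the Gevrey class. These statements fail as written. Section 6 gives a counterexample and identifies the faulty step.

### 1.2 Setting

Let $H=L^2((0,\infty),e^{z^2/4}dz)$, with norm $\|\cdot\|$ and inner product $(\cdot,\cdot)$, linear in the first slot. Put $D=\partial_z+z/2$. Let $\mathcal A_\rho$ be the space with norm
$$\|g\|_\rho^2=\int_{\mathbb R}e^{2\rho|k|}\|\hat g(k)\|^2dk,$$
where the hat is the unitary Fourier transform in $x$. We write
$$
s=\log(1+t),\qquad z=\frac y{\sqrt{1+t}},\qquad u=\kappa\Phi(z)+e^{-s}w(s,x,z),\qquad g=Dw. \tag{1}
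$$
Up to scaling, $g$ is the good unknown of [8].

An *analytic solution* on $[0,T)$ is a distributional solution of (P) such that, for every $S<\log(1+T)$, there is $\rho>0$ with
$$g\in C([0,S];\mathcal A_\rho),\qquad Dg\in L^2(0,S;\mathcal A_\rho).$$

A *classical solution* on $[0,T)$ is a solution with the following properties:

- $u,u_x,u_{xx}$ are continuous on $[0,T)\times\mathbb R\times[0,\infty)$;
- $u$ and $u_x$ are bounded for $t\le T'$, for every $T'<T$;
- for each $x$, the functions $u$ and $u_x$ are $C^{1,2}$ in $(t,y)$ for $t,y>0$, and the equation and its $x$-derivative hold there.

Analytic solutions are classical (Lemma 5).

### 1.3 New results

**Theorem 1 (existence).** Fix $\sigma>0$. There are $c=c(\sigma)>0$, constants $C_j=C_j(\sigma)$ and an absolute constant $\delta>0$ with the following property. Suppose that $\|Dw_0\|_{2\sigma}\le\varepsilon\le c$. Then (P) has a unique maximal analytic solution, on an interval $[0,T)$, and:

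(a) For every $\kappa\in\mathbb R$, we have $T\ge e^{c/\varepsilon}$.

(b) If $|\kappa|\ge e^{-c/\varepsilon}$, then $T=\infty$. With $\mu=\min(1,|\kappa|)$, for all $j\ge0$ and $t\ge0$,
$$
\big\|\partial_x^j\big(u(t)-\kappa\Phi(y/\sqrt{1+t})\big)\big\|_{L^\infty}\le \frac{C_j\,\varepsilon}{(1+t)(1+\mu t)^{\delta}}. \tag{2}
$$

The norm of the data in [8], with their $\tau_0$ equal to $\sigma$, dominates $\|Dw_0\|_{2\sigma}$. So the answer to their question is yes for every $\kappa\neq0$. For $\kappa=0$ it is no.

**Theorem 2 (blow-up with no size condition).** Let $u$ be a classical solution of (P) on $[0,T)$ with $\kappa=0$ and $u_0(0,y)\equiv0$. Put $a_0(y)=-\partial_xu_0(0,y)$. Assume that $a_0\not\equiv0$, that $ya_0\in L^1$, and that
$$M:=\int_0^\infty y\,a_0(y)\,dy\ \ge0 .$$
Then $T<\infty$. If $M>0$, then $T\le R_0^2e^{C/M}$. Here $C$ is absolute, and $R_0=R_0(a_0)$ is unchanged when $a_0$ is multiplied by a positive constant.

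No pointwise sign is imposed on $a_0$. Without any assumption on $M$, at least one of the two data $\pm u_0$ has no global classical solution.

**Theorem 3 (sharpness).** Fix $f$ with
$$f(x,0)=f(0,y)=0,\qquad \|Df\|_{2\sigma}\le1,\qquad \int_0^\infty yf_x(0,y)\,dy<0,$$
and take $w_0=\varepsilon f$. There is a constant $C_f$ such that:

(a) If $\kappa=0$ and $\varepsilon$ is small, then $e^{c/\varepsilon}\le T\le e^{C_f/\varepsilon}$.

(b) Let $L\ge1$, let $\varepsilon$ be small in terms of $\sigma,f,L$, and let $|\kappa|\le e^{-(L+3)C_f/\varepsilon}$. Then either $T\le e^{C_f/\varepsilon}$, or $(1+t)(|u_x|+|u_{xx}|)>L$ at some point with $t\le e^{C_f/\varepsilon}$.

Thus both conclusions of Theorem 1 become false if the constant $c$ in the exponents is replaced by a large one. We do not decide which alternative holds in Theorem 3(b) when $\kappa\ne0$.

### 1.4 Method

Theorem 1 rests on the idea used by Paicu and Z. Zhang [12] for the Navier–Stokes equations, following Chemin [1] and Chemin, Gallagher and Paicu [2]. One lets the radius of analyticity decrease at a rate $\dot\theta$ given by a norm of the solution. In an energy estimate, this absorbs the lost derivative. Global existence follows if dissipation makes $\int_0^\infty\dot\theta$ small. The idea was first applied to (P) in [15].

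Diffusion alone gives $\theta\approx\varepsilon\log t$, which diverges. We use the transport by the shear flow, which cancels in the usual energy estimate, as an additional source of damping. It damps the frequency $k$ once $|\kappa k|t\gtrsim1$. We capture this with a hypocoercive functional in the spirit of [5] (see [4] for passive scalars), and we build the gain into the Fourier weight. The total loss of radius becomes $O(\varepsilon\log(2+1/|\kappa|))$.

Theorem 2 is a critical Fujita-type phenomenon [7] for the equation on the axis introduced in [6]. Weighted averages on the axis were used in [11]. We combine a coercivity identity, (14) below, with the device of differentiating in the scale of the test function, due to Ikeda and Sobajima [9].

Below, $C$ denotes absolute constants and $C_\sigma$ denotes constants depending only on $\sigma$.

## 2. Reformulation

Let $V=\{h\in H:Dh\in H\}$, with $\|h\|_V=\|h\|+\|Dh\|$. Compactly supported smooth functions on $[0,\infty)$ are dense in $V$. Put
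$$
G=\pi^{-1/4}e^{-z^2/4},\qquad Ih(z)=\int_0^zh,\qquad Kh(z)=e^{-z^2/4}\int_0^ze^{\zeta^2/4}h(\zeta)\,d\zeta .
$$
Then $\|G\|=1$, $DG=0$ and $G^2e^{z^2/4}=\Phi'$. The function $Kh$ is the unique solution of $Dw=h$ with $w(0)=0$.

**Lemma 4.** For $h\in V$,
$$\|h_z\|^2=\|Dh\|^2+\tfrac12\|h\|^2,\qquad \|h-(h,G)G\|^2\le2\|Dh\|^2. \tag{3}$$
For $h\in H$,
$$\|Kh\|+\|\partial_zKh\|+\|Kh\|_{L^\infty}+\|IKh\|_{L^\infty}\le C\|h\|. \tag{4}$$

*Proof.* For the identity, expand $\|Dh\|^2$ and integrate the cross term by parts.

If $h=Gf$, then $\|h\|^2=\int|f|^2\Phi'$ and $\|Dh\|^2=\int|f'|^2\Phi'$. The Poincaré inequality for the Gaussian measure of variance $2$, applied to the even extension of $f$, gives the inequality in (3).

Applied to the odd extension of $(Kh)/G$, it gives $\|Kh\|^2\le2\|h\|^2$, first for compactly supported $h$ and then by density. The rest of (4) follows from (3) and the embedding $H\subset L^1$. ∎

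In the variables (1), equation (P) becomes
$$
w_s-w_{zz}-\tfrac z2w_z-w+\kappa e^s(\Phi w_x-\Phi'Iw_x)+(ww_x-w_zIw_x)=0,\qquad w=Kg .
$$
Both expressions in parentheses vanish at $z=0$. Since $D\Phi'=0$ and $Dw_z=g_z-\frac12w$, applying $D$ to them gives $\Phi g_x$ and $-N(g,g)$ respectively, where
$$N(f,g)=-(Kf)\,g_x+\big(f_z-\tfrac12Kf\big)\,IKg_x .$$
So the equation reads
$$\partial_sKg-g_z-\tfrac12Kg+\kappa e^sK(\Phi g_x)=KN(g,g).$$

Pair this with $-\varphi_z$, where $\varphi\in V$. We have $(Kh,-\varphi_z)=(h,\varphi)$, and polarizing (3) gives $(g_z,\varphi_z)-\frac12(g,\varphi)=(Dg,D\varphi)$. We obtain the equation of [8] in self-similar variables:
$$
g_s+D^*Dg+\kappa e^s\Phi g_x=N(g,g)\quad\text{in }V'. \tag{5}
$$
Here $D^*Dg$ is the functional $\varphi\mapsto(Dg,D\varphi)$. The functions $-\varphi_z$ include all of $C_c^\infty(0,\infty)$, so (5) is equivalent to (P) in the analytic class.

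By Lemma 4,
$$
\|\widehat{N(f,g)}(k)\|\le C\int\|\hat f(k-\eta)\|_V\,|\eta|\,\|\hat g(\eta)\|\,d\eta. \tag{6}
$$

**Lemma 5.** Analytic solutions are classical.

*Proof.* Work on a compact time interval. By (4), for every $j$, the functions $\partial_x^jw$ and $\partial_x^jw_z$ are bounded and continuous in $(s,x)$ with values in $H$. Hence $\partial_x^ju$ and $\partial_x^jv$ are bounded and continuous, and $F_j=\partial_x^j(uu_x+vu_y)$ is bounded in $L^2_y$, uniformly in $(t,x)$.

For fixed $x$, the function $\partial_x^ju$ solves the Dirichlet heat equation with source $-F_j$. Heat kernel estimates show that $\partial_x^ju$ and $\partial_x^ju_y$ are locally Hölder continuous on $\{t>0,\ y\ge0\}$. This holds for all $j$, so every $F_j$ is locally Hölder continuous. Interior Schauder estimates complete the proof. ∎

## 3. Two estimates

### 3.1 Damping by the shear flow

**Lemma 6.** There is an absolute constant $\delta\in(0,\frac14)$, and there are quadratic forms $E_\alpha$ on $H$, for $\alpha\in\mathbb R$, such that
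$$\tfrac12\|h\|^2\le E_\alpha(h)\le2\|h\|^2$$
and the following holds. Let $\alpha(s)=\alpha_0e^s$ with $\alpha_0\in\mathbb R$, and let $h\in C_sH\cap L^2_sV$ solve
$$h_s+D^*Dh+i\alpha\Phi h=F,\qquad F\in L^2_sH .$$
Then $E(s)=E_{\alpha(s)}(h(s))$ satisfies
$$
E'+\|Dh\|^2+2\delta\frac{\alpha^2}{1+\alpha^2}E\le C\|F\|\,\|h\|. \tag{7}
$$

*Proof.* Let $\psi=(\Phi-\frac12)G\in V$. Since $G^2e^{z^2/4}=\Phi'$, we have $(\psi,G)=0$ and $\|\psi\|^2=\frac1{12}$. Put
$$p=(h,G),\qquad h^\perp=h-pG,\qquad q=(h,\psi)=(h^\perp,\psi),\qquad q_1=\big((\Phi-\tfrac12)h^\perp,\psi\big).$$
By (3), $|q|+|q_1|\le C\|Dh\|$. Testing the equation with $G$ and with $\psi$ gives
$$
p'=-i\alpha\big(\tfrac p2+q\big)+(F,G),\qquad
q'=-i\alpha\big(\tfrac q2+\tfrac p{12}+q_1\big)-(Dh,D\psi)+(F,\psi).
$$
Therefore
$$
(\operatorname{Im}q\bar p)'=-\tfrac\alpha{12}|p|^2+\alpha|q|^2-\alpha\operatorname{Re}(q_1\bar p)-\operatorname{Im}\big((Dh,D\psi)\bar p\big)+O(\|F\|\|h\|).
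$$

Let $\Gamma=\alpha/(1+\alpha^2)$ and $\beta=|\alpha|/\sqrt{1+\alpha^2}\le1$. Then $\alpha\Gamma=\beta^2$ and $|\partial_s\Gamma|\le|\Gamma|\le\min(\beta,\frac12)$. Hence, for an absolute constant $C_*\ge1$,
$$
\begin{aligned}
(\Gamma\operatorname{Im}q\bar p)'&\le-\tfrac1{12}\beta^2|p|^2+C\beta|p|\|Dh\|+C\|Dh\|^2+C\|F\|\|h\|\\
&\le-\tfrac1{24}\beta^2|p|^2+C_*\|Dh\|^2+C\|F\|\|h\| .
\end{aligned}
$$

Set $\gamma=1/(2C_*)$ and
$$E_\alpha(h)=\|h\|^2+\gamma\Gamma\operatorname{Im}q\bar p .$$
This form has the stated bounds. Since $(\|h\|^2)'=-2\|Dh\|^2+2\operatorname{Re}(F,h)$, we get
$$E'\le-\tfrac32\|Dh\|^2-\tfrac\gamma{24}\beta^2|p|^2+C\|F\|\|h\|.$$
By (3), $\beta^2E\le2\beta^2|p|^2+4\|Dh\|^2$. So (7) holds with $\delta=\gamma/96$. ∎

### 3.2 The nonlinear term

Write $\langle k\rangle=1+|k|$. For $\rho,r\ge0$ define
$$\Lambda(k)=e^{\rho\langle k\rangle}\langle k\rangle^2(1+r^2k^2)^{\delta/2},$$
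$$X(g)=\|\Lambda\hat g\|_{L^2_kH},\qquad Y(g)=X(Dg),\qquad Z(g)=\|\langle k\rangle^{1/2}\Lambda\hat g\|_{L^2_kH}.$$
We have $(1+r^2k^2)^{\delta/2}\ge\max(1,|rk|^\delta)$ and $\delta<\frac14$. The Cauchy–Schwarz inequality therefore gives
$$
\int e^{\rho\langle k\rangle}\langle k\rangle\|\hat g(k)\|\,dk\le C(1+r)^{-\delta}X(g). \tag{8}
$$

**Lemma 7.** Uniformly in $\rho,r\ge0$,
$$
\int\Lambda^2\|\widehat{N(f,g)}\|\,\|\hat h\|\,dk\le C(1+r)^{-\delta}\big(X(f)+Y(f)\big)Z(g)Z(h).
$$

*Proof.* Insert (6) and write $k=\ell+\eta$. Note that $e^{\rho\langle k\rangle}\le e^{\rho\langle\ell\rangle}e^{\rho\langle\eta\rangle}$.

Suppose first that $|\ell|\le|\eta|$. Then $|k|\le2|\eta|$. Using also $\langle\eta\rangle\le\langle k\rangle\langle\ell\rangle$, we get
$$\Lambda(k)|\eta|\le C\,e^{\rho\langle\ell\rangle}\langle\ell\rangle\cdot\Lambda(\eta)\langle\eta\rangle^{1/2}\cdot\langle k\rangle^{1/2}.$$
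Young's convolution inequality, with (8) applied to $f$ and $Df$, gives the required bound for this region.

If $|\ell|>|\eta|$, then $\Lambda(k)|\eta|\le C\Lambda(\ell)\,e^{\rho\langle\eta\rangle}\langle\eta\rangle$. Young's inequality, with (8) applied to $g$, bounds this region by
$$C(1+r)^{-\delta}\big(X(f)+Y(f)\big)X(g)X(h).$$
Since $X\le Z$, the lemma follows. ∎

## 4. Proof of Theorem 1

Let $\mu=\min(1,|\kappa|)$, which may be zero. Put $S^*=2c/\varepsilon$ in case (a) and $S^*=\infty$ in case (b). Since $\varepsilon\le c$, we have $e^{S^*}-1\ge e^{c/\varepsilon}$. So it suffices to solve (5) for $s<S^*$.

**Step 1: approximation.** Let $P_n$ be the projection onto $|k|\le n$. Replace the right side of (5) by $P_nN(g,g)$, and take the datum $P_nDw_0$.

The linear part of (5) generates an evolution whose norm in $C_sL^2_kH\cap L^2_sL^2_kV$ is controlled by the datum and by the source in $L^1_sL^2_kH$. For functions with frequencies in $[-n,n]$, on a time interval of length $S$, (6) gives
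$$\|P_nN(f,g)\|_{L^1_sL^2_kH}\le C\,n^{3/2}S^{1/2}\|f\|_{L^2_sL^2_kV}\|g\|_{L^\infty_sL^2_kH}.$$
The contraction principle gives a real solution $g_n$. It continues as long as its $L^2_kH$ norm stays bounded.

**Step 2: the radius of analyticity.** In the weight $\Lambda$, take
$$r=\mu e^s,\qquad\rho=\tfrac32\sigma-\lambda\theta(s),$$
where $\lambda$ is an absolute constant chosen below. Write $X,Y,Z$ for the norms of $g_n(s)$. Define $\theta$ by
$$
\dot\theta=\nu(s)\,(X+Y),\qquad\theta(0)=0,\qquad\nu(s)=(1+\mu e^s)^{-\delta}. \tag{9}
$$
Because the frequencies are bounded, (9) is an ordinary differential equation that is locally Lipschitz in $\theta$, with a Lipschitz constant locally integrable in $s$. We work on the maximal subinterval of $[0,S^*)$ on which $g_n$ exists and $\rho\ge\sigma$.

Apply Lemma 6 to $\hat g_n(k)$ with $\alpha=\kappa ke^s$. Since $\mu\le|\kappa|$,
$$\partial_s\log\Lambda\le-\lambda\dot\theta\langle k\rangle+\delta\frac{\alpha^2}{1+\alpha^2}.$$
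The damping term in (7) absorbs the last term. Thus $\mathcal E=\int\Lambda^2E_\alpha(\hat g_n)\,dk$ satisfies, by Lemma 7 and (9),
$$
\mathcal E'+Y^2+\lambda\dot\theta Z^2\le C\int\Lambda^2\|\widehat{N(g_n,g_n)}\|\,\|\hat g_n\|\,dk\le C'\dot\theta Z^2,
$$
with $C'$ absolute. Take $\lambda=C'$.

At $s=0$ we have $\Lambda\le e^{3\sigma\langle k\rangle/2}\langle k\rangle^3\le C_\sigma e^{2\sigma|k|}$. Therefore
$$
X(s)^2+\int_0^sY^2\le C_\sigma\varepsilon^2. \tag{10}
$$

**Step 3: the total loss of radius.** We have $\nu\le1$. If $\mu>0$, we also have $\int_0^\infty\nu\le\log(1/\mu)+1/\delta$. By (9) and (10),
$$
\theta(s)\le C_\sigma\varepsilon\Big(\int_0^s\nu+\Big(\int_0^s\nu^2\Big)^{1/2}\Big)\le C_\sigma\varepsilon\Big(1+\min\Big\{s,\log\frac1\mu\Big\}\Big).
$$
In both cases (a) and (b), the right side is at most $3C_\sigma c$ for $s<S^*$. Choose $c$ so that $3\lambda C_\sigma c\le\sigma/4$. Then $\rho\ge\frac54\sigma$. By continuation, $g_n$ exists on $[0,S^*)$ and satisfies (10) there, with $\rho\ge\sigma$.

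**Step 4: passage to the limit.** Fix a finite $S<S^*$. The bound (10) holds, uniformly in $n$, with the fixed radius $\rho=\sigma$. By the equation and (6), $\partial_sg_n$ is bounded in $L^2(0,S;L^2_xV')$.

By the Aubin–Lions lemma and interpolation in $x$, along a subsequence $g_n$ and $\partial_xg_n$ converge strongly in $L^2$ on bounded subsets of $[0,S]\times\mathbb R\times[0,\infty)$. Also $\partial_zg_n$ converges weakly. The values of $Kh$ and $Ih$ at $z$ depend only on $h|_{[0,z]}$, so we can pass to the limit in $N$.

A diagonal argument gives a solution $g$ of (5) on $[0,S^*)$ that satisfies (10) with $\rho=\sigma$. By (6), $N(g,g)\in L^2(0,S;\mathcal A_\sigma)$, and the same is true of $\Phi g_x$. The Lions–Magenes lemma then gives $g\in C([0,S];\mathcal A_\sigma)$.

Finally, (4) and (8) give
$$\|\partial_x^jw(s)\|_{L^\infty}\le C\int|k|^j\|\hat g(s,k)\|\,dk\le C_j\,\varepsilon\,\nu(s),$$
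which implies (2).

**Step 5: uniqueness.** Let $g_1,g_2$ be analytic solutions on $[0,S]$ with the same datum and a common radius $2\rho_0$. Their difference $d$ solves the linear equation in (5) with source $N(g_1,d)+N(d,g_2)$.

Use the weight $\Lambda$ with $r=0$ and $\rho=\rho_0-\int_0^s\vartheta$, where $\vartheta\ge0$. While $\rho\ge0$, the plain energy identity and Lemma 7 give
$$
\tfrac12\big(X(d)^2\big)'+Y(d)^2+\vartheta Z(d)^2\le Y(d)^2+C\big[1+X(g_1)+Y(g_1)+Z(g_2)^2\big]Z(d)^2 .
$$
Let $\vartheta$ be $C$ times the bracket, evaluated at the fixed radius $\rho_0$. This function is integrable, so $d=0$ for a positive time. The argument can be restarted at any time at which $d=0$, and $d$ is continuous. Hence $d=0$ on $[0,S]$. ∎

## 5. Proofs of Theorems 2 and 3

### 5.1 The equations on the axis

Let $u$ be a classical solution. On $x=0$ put
$$b=u,\qquad a=-u_x,\qquad A=\int_0^ya\,dy'=v,\qquad Q=\int_0^yu_{xx}\,dy'=-v_x .$$
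Both $a$ and $b$ vanish at $y=0$. Equation (P) and its $x$-derivative give
$$b_t+Ab_y-b_{yy}=ab, \tag{11}$$
$$a_t-a_{yy}+(Aa)_y=2a^2+2bQ_y-(Qb)_y. \tag{12}$$

Suppose that $|a(t,y)|\le\ell(t)$ on a compact time interval, with $\ell$ continuous. Then
$$
\|b(t)\|_{L^\infty}\le\|b(0)\|_{L^\infty}\exp\int_0^t\ell . \tag{13}
$$
Indeed, $b$ is bounded and $|A|\le\ell y$. So the maximum principle applies to (11), and it bounds $\pm b\exp(-\int_0^t\ell)$ by $\|b(0)\|_{L^\infty}+\eta e^{(2+2\max\ell)t}(1+y^2)$ for every $\eta>0$.

To see the mechanism, suppose that $b=0$ and that $a$ decays rapidly. Then (12) gives
$$\frac d{dt}\int_0^\infty ya\,dy=2\int_0^\infty ya^2\,dy+\frac12\Big(\int_0^\infty a\,dy\Big)^2 .$$
We now prove a localized form of this monotonicity that needs no decay.

### 5.2 A test function inequality

Let $\omega(y)=(1+y^3)^{-1}$ and $\chi(t)=(1-t^2)_+^2$. For $R>0$ with $R^2<T$, set
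$$W_R(t,y)=y\,\omega(y/R)\,\chi(t/R^2),$$
and define
$$
J(R)=\iint a^2W_R,\qquad M_R=\int_0^\infty ya(0,y)\,\omega(y/R)\,dy,\qquad \mathcal R_R=\iint b\,\big(2Q_yW_R+Q\,\partial_yW_R\big).
$$
Double integrals are over $0<t<R^2$, $y>0$.

**Lemma 8.** Suppose that, for $t\le R^2$, either $b\equiv0$ or $Q_y$ is bounded. There is an absolute constant $B$ such that
$$M_R+\mathcal R_R+\tfrac12J(R)\le\big(B\,R\,J'(R)\big)^{1/2}.$$

*Proof.* Testing (12) with $W_R$ gives
$$
M_R+\mathcal R_R+\iint\big(2a^2W_R+Aa\,\partial_yW_R\big)=-\iint a\,(\partial_t+\partial_y^2)W_R .
$$
This is justified by cutoffs. At infinity, $a$ and $b$ are bounded, $Aa$ and $Qb$ are $O(y)$, and $\partial_y^jW_R=O(y^{-2-j})$. A cutoff at distance $\eta$ from the wall produces an error $O(\eta+\sup_{y\le2\eta}|a|)$, because $W_R=O(y)$. This error tends to zero.

*The nonlinear term.* Write $\omega_R=\omega(\cdot/R)$. Since $A_y=a$, we have $\int\omega_RAa=-\frac12\int\omega_R'A^2$. Completing the square gives
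$$
\int_0^\infty\big(2y\omega_Ra^2+(y\omega_R)'Aa\big)\,dy
=\int_0^\infty\big(2y\omega_R+\tfrac12y^2\omega_R'\big)a^2\,dy-\frac12\int_0^\infty\omega_R'\,(A-ya)^2\,dy. \tag{14}
$$
Because $0\le-y\omega_R'\le3\omega_R$, the right side is at least $\frac12\int y\omega_Ra^2$. Multiplying by $\chi(t/R^2)$ and integrating in $t$ gives the lower bound $\frac12J(R)$.

*The linear term.* Let $W_R^*=R\,\partial_RW_R$. With $\xi=y/R$ and $\tau=t/R^2$,
$$W_R^*=R\big(\xi^2|\omega'(\xi)|\chi(\tau)+2\xi\omega(\xi)\,\tau|\chi'(\tau)|\big),$$
which is positive on the domain of integration. By dominated convergence, $J$ is $C^1$ and $RJ'(R)=\iint a^2W_R^*\ge0$. The Cauchy–Schwarz inequality bounds the linear term by $(BRJ')^{1/2}$, where
$$B=\iint\frac{|(\partial_t+\partial_y^2)W_R|^2}{W_R^*}.$$
By scaling, $B$ does not depend on $R$. We have
$$(\xi\omega)''=\frac{6\xi^2(\xi^3-2)}{(1+\xi^3)^3},\qquad\xi^2|\omega'|=\frac{3\xi^4}{(1+\xi^3)^2},\qquad|\chi'|=4\tau(1-\tau^2).$$
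Compare the time derivative with the second term of $W_R^*$, and the space derivative with the first. This gives
$$
B\le2\int_0^1\!\!\int_0^\infty\Big(2(1-\tau^2)\,\xi\omega(\xi)+12\chi(\tau)\frac{(\xi^3-2)^2}{(1+\xi^3)^4}\Big)\,d\xi\,d\tau<\infty.\qquad∎
$$

We record a consequence. Suppose that $M>0$, that Lemma 8 applies for $R_0\le R\le R_1$, and that $M_R+\mathcal R_R\ge M/2$ on this interval. Then $F=M+J$ satisfies $RF'\ge F^2/(4B)$. Integrating $-(1/F)'\ge1/(4BR)$ and using $F(R_0)\ge M$, we obtain
$$
R_1^2\le R_0^2\,e^{8B/M}. \tag{15}
$$

### 5.3 Proof of Theorem 2

By (13), $b\equiv0$, so $\mathcal R_R=0$. By dominated convergence, $M_R\to M$ as $R\to\infty$.

Suppose that $M>0$. Choose $R_0$ so that $M_R\ge\frac34M$ for all $R\ge R_0$. This choice is unaffected by multiplying $a_0$ by a positive constant. Inequality (15) holds for every $R_1\ge R_0$ with $R_1^2<T$. Hence $T\le R_0^2e^{8B/M}$.

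Suppose that $M=0$ and $T=\infty$. Since $a$ is continuous and $a_0\not\equiv0$, we have $J(R)\ge J(1)>0$ for $R\ge1$. For all large $R$ it follows that $M_R\ge-\frac14J(R)$. Lemma 8 then gives $-(1/J)'\ge1/(16BR)$. This is impossible, because $1/J>0$ and $\int^\infty dR/R=\infty$. ∎

### 5.4 Proof of Theorem 3

Here $M=\varepsilon M_f$, where $M_f=-\int_0^\infty yf_x(0,y)\,dy>0$. The number $R_0$ chosen above depends only on $f$. Put
$$C_f=9B/M_f,\qquad T_1=e^{C_f/\varepsilon}=e^{9B/M}.$$
For small $\varepsilon$ we have $T_1-1>R_0^2e^{8B/M}$. Part (a) now follows from Theorem 1(a), Lemma 5 and the bound just proved.

For (b), suppose that $T>T_1$ and that $|u_x|+|u_{xx}|\le L/(1+t)$ for $t\le T_1$. Since $b(0,y)=\kappa\Phi(y)$, estimate (13) gives
$$|b|\le|\kappa|(1+t)^L\le T_1^{-3}\qquad\text{for }t\le T_1-1 .$$
Also $|Q_y|\le L$, $|Q|\le Ly$ and $y|\partial_yW_R|\le2W_R$. So, for $R^2\le T_1-1$ and small $\varepsilon$,
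$$|\mathcal R_R|\le CL\,T_1^{-3}R^4\le CL/T_1\le M/4 .$$
Thus (15) applies with $R_1^2=T_1-1$, which is a contradiction. ∎

## 6. The global existence statements in [13a, 13b]

We refer to Theorem 1.1 of each paper, in the arXiv versions. Take zero outer flow and
$$u_0(x,y)=\varepsilon\,xe^{-x^2}\phi'(y),\qquad 0\le\phi\in C_c^\infty(0,\infty),\quad\phi\not\equiv0 .$$
This datum is entire in $x$, smooth and compactly supported in $y$, and satisfies $\int_0^\infty u_0\,dy=0$. For small $\varepsilon$ it meets the hypotheses of both theorems.

The solutions asserted there would be classical. Indeed, locally in time and uniformly in $x$, their bounds give $\partial_x^ju\in L^\infty_tL^2_y\cap L^2_tH^1_y$ with a Gaussian weight. Hence $F_j\in L^2_tL^2_y$ and $\partial_x^ju\in C_tH^1_y$, and the proof of Lemma 5 applies. But $M=\varepsilon\int\phi>0$, so Theorem 2 rules out a global classical solution.

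The faulty step is in the proof of Lemma 3.2 of [13a]. There $\partial_x\int_0^\infty u\,dy=-\int_0^\infty v_y\,dy$ is evaluated as $v|_{y=0}=0$, and it is concluded that $\int_0^\infty u\,dy=0$ for all time. This omits $v|_{y=\infty}$, which is not prescribed in (P). For $\kappa=0$ the correct balance is
$$\partial_t\int_0^\infty u\,dy+\partial_x\int_0^\infty u^2\,dy=-u_y|_{y=0},$$
so the zero-mean condition is not propagated in general. The same condition is used for all time in [13b], where the stream function is taken to vanish both at the wall and at infinity.
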